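\documentclass[10pt]{amsart}
\usepackage{amsfonts, amssymb, amsthm, amsmath}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ue}{U}\DeclareMathOperator{\Ze}{Z}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Hom}{Hom}
\newcommand{\g}{\mathfrak g}\newcommand{\Gm}{\mathbb G_m}\newcommand{\Oo}{\mathcal O}\newcommand{\Y}{\mathcal Y}
\begin{document}
\title{On the birational classification of W-algebras of classical type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Consider the W-algebras attached to the nilpotent orbits of a symplectic or orthogonal Lie algebra $\g$ over an algebraically closed field of characteristic 0. We show that two of them have quotient fields which are isomorphic over the center of $\Ue(\g)$, up to Weyl factors, if and only if their partitions are connected by five explicit moves. In particular, different distinguished orbits always give different skew fields. The same classification holds for the Poisson fields of Slodowy slices.
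\end{abstract}
\maketitle

\section{Introduction}
I.~Gelfand and A.~Kirillov~\cite{GK} proposed to classify enveloping algebras by their quotient fields, and conjectured that an algebraic Lie algebra always gives a Weyl skew field. The classification problem makes sense for the W-algebras $\Ue(\g,e)$ of a simple Lie algebra $\g$. All of them have the same center $\Ze(\g)$, and for a regular nilpotent element the W-algebra is $\Ze(\g)$ itself. So the conjecture is one case of a general question: for which $e$ and $e'$ do $\Ue(\g,e)$ and $\Ue(\g,e')$ have the same quotient field over $\Ze(\g)$, up to Weyl factors?

In type $A$ this holds for all $e,e'$~\cite{GK,FMO}. For $e=0$ and $e'$ regular it fails in every other type. This is due to A.~Premet~\cite{Pr2} outside types $C$ and $G_2$, and to B.~Gavrish~\cite{Ga} in general and in the presence of extra Weyl factors. In the positive direction A.~Petukhov~\cite{Pe}, building on~\cite{Pr1}, showed that it holds for $e=0$ and $e'$ minimal; see also~\cite{Li}. Related decompositions are studied as reduction by stages and inverse Hamiltonian reduction~\cite{GJ,BN}. None of these results separates two W-algebras of $\g$ for both of which the conjecture fails.

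Our goal is to answer the question completely in types $B$, $C$ and $D$ (Theorem~\ref{T1}). The quotient field turns out to remember the orbit, apart from five families of coincidences which generalize Petukhov's theorem. The main new step is Theorem~\ref{Tconj}: a birational symplectomorphism between generic fibers of Slodowy slices can only move a point inside its \emph{rational} conjugacy class. This turns the problem into one about quadratic forms.

Several tools are borrowed. Reduction modulo $p$ was applied to the conjecture in~\cite{Pr2}, and we use it in the form developed in~\cite{BK,Ts}. The generic torus entered the subject in~\cite{CKPR}, and anisotropic quadratic forms give the obstruction in~\cite{Ga}. Our isomorphisms rest on I.~Losev's quantum slices~\cite{Lo}. We do not treat the exceptional types, nor isomorphisms which act nontrivially on $\Ze(\g)$.

Throughout, $\mathbb F$ is an algebraically closed base field of characteristic 0.

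\section{W-algebras}\label{SW}
Let $\g\cong\g^*$ be a simple Lie algebra of rank $l$, with adjoint group $G$, Cartan subalgebra $\mathfrak t$ and Weyl group $\mathsf W$. Put $\mathfrak c=\mathfrak t/\mathsf W$. For each nilpotent orbit we fix an $\mathfrak{sl}_2$-triple $\{e,h,f\}$ defined over $\mathbb Q$. Let $Q_e\subset G$ be its centralizer and $S_e=e+\g^f$ the Slodowy slice. We recall some facts from~\cite{Pr0,GG,Pr1}.

The group $\Gm$ acts on $S_e$ by $s\cdot y=s^2\mathrm{Ad}(s^{-h})y$. The linear coordinates have degrees $d_i\ge2$, and the Poisson bracket has degree $-2$. The map $G\times S_e\to\g$ is smooth, and $S_e\cap Ge=\{e\}$. The map $S_e\to\mathfrak c$ is flat with integral fibers $X_{e,c}$, which are symplectic for regular $c$. There is a unipotent group $\mathsf M$ with Lie algebra $\mathfrak m$ such that $\mathsf M\times S_e\cong e+\mathfrak m^\perp$, and
$$\Ue(\g,e)=(\Ue(\g)/\Ue(\g)\mathfrak m_e)^{\mathsf M},\qquad \mathfrak m_e=\{\xi-(e,\xi):\xi\in\mathfrak m\}.$$
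This is a filtered quantization of $S_e$. It carries an action of $Q_e$ whose differential is inner.

Now let $\g$ be $\mathfrak{sp}(V)$ with $N=\dim V\ge4$, or $\mathfrak{so}(V)$ with $N\ge7$; we call such $\g$ \emph{classical}. An integer is \emph{good} if it is even (for $\mathfrak{sp}$) or odd (for $\mathfrak{so}$), and \emph{bad} otherwise. Let $\lambda$ be the partition of $e$ and $m_j$ the multiplicity of $j$ in $\lambda$. The space $M_j\subset V$ of lowest weight vectors of weight $1-j$ has dimension $m_j$. The form $B_j(v,w)=(e^{j-1}v,w)$ on $M_j$ is nondegenerate; it is symmetric for good $j$ and skew for bad $j$. The space $\g^f$ is the direct sum of the following pieces:

(i) for $0\le i<j$, the operators $f^i\otimes A$, of degree $2+2i$, where $A\in\mathrm{End}\,M_j$ is skew-adjoint for even $i$ and self-adjoint for odd $i$;

(ii) for $0\le i<j<j'$, a copy of $M_j\otimes M_{j'}$, of degree $2+j'-j+2i$.

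Table~1 lists five moves on partitions. The conditions refer to the partition before the move, and zero parts are discarded. Moves IV and V are allowed only if $\g$ is orthogonal and $m_1\in\{2,3\}$. In them $j$ is the least part which remains after deleting $(1,1)$.
$$\mbox{Table~1}$$
$$\begin{array}{|c|l|l|}\hline
\mathrm{I}&(j,j,j,j)\to(j+1,j+1,j-1,j-1)&j\mbox{ good}\\\hline
\mathrm{II}&(j,j)\to(j+1,j-1)&j\mbox{ bad, all }m_i\mbox{ even}\\\hline
\mathrm{III}&(j,j)\to(j+2,j-2)&j\ge2\mbox{ good, }m_j=2,\mbox{ all }m_i\mbox{ even}\\\hline
\mathrm{IV}&(j,1,1)\to(j+2)&j\mbox{ remains once}\\\hline
\mathrm{V}&(j,j,1,1)\to(j+1,j+1)&j\mbox{ remains at least twice}\\\hline
\end{array}$$
We call $\lambda$ \emph{reduced} if

(R1) $m_j\le3$ for all good $j$, and $m_1\le1$ if $\g$ is orthogonal;

(R2) $\lambda$ is not the result of a move II or III.\\
Every partition is connected to a reduced one. Indeed, moves I, IV and V raise the partition, so applying them as long as possible gives (R1). If (R2) then fails, we undo one move II or III. This preserves (R1) and makes all multiplicities even, which implies (R2).

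\subsection{Quotient fields and W-algebras}
Let $W_d$ be the Weyl algebra in $2d$ generators. For $\Ze(\g)$-algebras $A$ and $B$ which are Ore domains, $A\approx B$ means that their quotient fields are isomorphic over $\Ze(\g)$. Here is our main result.

\begin{theorem}\label{T1}
Let $e,e'$ be nilpotent elements of a classical Lie algebra $\g$. The following are equivalent:

(1) $\Ue(\g,e)\otimes W_m\approx\Ue(\g,e')\otimes W_{m'}$ for some $m,m'\ge0$;

(2) for some $m,m'\ge0$ there is a birational Poisson map $S_e\times\mathbb A^{2m}\dashrightarrow S_{e'}\times\mathbb A^{2m'}$ over $\mathfrak c$, where the affine spaces have the standard symplectic structure;

(3) the partitions of $e$ and $e'$ are connected by the moves of Table~1 and their inverses.\\
Each equivalence class contains exactly one reduced partition.
\end{theorem}

For example, the classes for $\mathfrak{sp}_6$ are
$$\{(1^6),(2,1^4)\},\qquad\{(2^2,1^2),(2^3),(4,1^2)\},\qquad\{(3^2),(4,2)\},\qquad\{(6)\}.$$

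\begin{corollary}
Conditions (1)--(3) never hold for two different distinguished orbits. In particular, the number of classes grows faster than any power of the rank.
\end{corollary}
\begin{proof}
Distinguished orbits correspond bijectively to partitions into distinct good parts. Such a partition satisfies (R1). If it fails (R2), it arises from $(N/2,N/2)$, which is reduced, is not distinguished, and admits only one of the moves II, III.
\end{proof}

The proof of Theorem~\ref{T1} is organized as follows. Section~\ref{Ssplit} realizes the moves by isomorphisms. Section~\ref{Sp} passes from (1) to a version of (2). Section~\ref{Stor} deduces that the two slices meet the same rational conjugacy classes. Section~\ref{Squad} attaches quadratic forms to these classes, and Section~\ref{SprT} reads the reduced partition off them.

\section{Splitting off Weyl algebras}\label{Ssplit}
Let $T_e$ be a maximal torus of $Q_e$. Choose a basis $z_1,z_2,\dots$ of $\g^f$ consisting of vectors of degrees $d_i$ and $T_e$-weights $\beta_i$. The next statement holds in all types.

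\begin{proposition}\label{Psplit}
Suppose that a rational cocharacter $\nu$ and a cocharacter $\eta$ of $T_e$ satisfy
$$\langle\beta_1,\nu\rangle=d_1,\qquad\langle\beta_i,\nu\rangle<d_i\quad(i>1),\qquad\langle\beta_1,\eta\rangle=1.$$
Then $e'=e+z_1$ is nilpotent, and $\Ue(\g,e)\approx\Ue(\g,e')\otimes W_d$ for some $d$. Moreover, $S_e$ is Poisson birational to $S_{e'}\times\mathbb A^{2d}$ over $\mathfrak c$.
\end{proposition}

We use the following facts from~\cite[2.1--2.3]{Lo}. Complete a quantization over $\mathbb F[\hbar]$ at a point fixed by a torus. The completion is, equivariantly, the completed tensor product of a formal Weyl algebra $\widehat W$ and an algebra whose Poisson tensor vanishes at the closed point. The second factor is called the \emph{slice}. It is unique up to an equivariant isomorphism fixing central elements, because two decompositions differ by automorphisms of the form $\exp(\hbar^{-2}\mathrm{ad}\,z)$. If $H_\hbar$ is the Rees algebra of $\Ue(\g,e)$, then
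\begin{equation}\label{Elos}\Ue_\hbar(\g)^{\wedge e}\cong\widehat W\,\widehat\otimes\,H_\hbar^{\wedge e},\end{equation}
equivariantly for $Q_e\times\Gm$ and compatibly with $\Ze(\g)$. This isomorphism comes from a $G$-equivariant one, between formal neighborhoods of free orbits, which preserves moment maps. Hence modulo $\hbar$ it identifies the germ of a $G$-stable subvariety $Z$ with the product of a formal disc and the germ of $Z\cap S_e$.

\begin{proof}
Regrade $H_\hbar$ by giving the $i$-th generator degree $d_i-\langle\beta_i,\nu\rangle$ and $\hbar$ degree 1, and clear denominators. The corresponding one-parameter subgroup of $T_e\times\Gm$ fixes $e'$ and rescales the invariants of $\g$. So $e'$ is nilpotent. Let $H'_\hbar$ be the Rees algebra of $\Ue(\g,e')$.

We first show that the slice of $H_\hbar$ at $e'$ is the completion of $H'_\hbar$, equivariantly for this subgroup (compare~\cite[3.2]{Lo}). By homogeneity,~\eqref{Elos} sends elements of $\g$ to series in the generators of $\widehat W$ with coefficients in $H_\hbar$. We obtain a map $\Ue_\hbar(\g)\to\widehat W\,\widehat\otimes\,H_\hbar^{\wedge e'}$. Modulo $\hbar$, the Jacobian along $S_e$ is a homogeneous function which is nonzero at $e$, and hence is constant. So the map identifies its target with a completion of $\Ue_\hbar(\g)$. The point of completion lies in $Ge'$, since~\eqref{Elos} respects nilpotent orbit closures. Uniqueness of slices proves the claim.

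The first generator $a$ has degree 0 and the others have positive degree. The derivation $\hbar^{-2}\mathrm{ad}\,a$ has negative degree, so it is locally nilpotent and we may invert $a$. The cocharacter $-\eta$ gives an element $b\in H_\hbar$ such that $\hbar^{-2}\mathrm{ad}\,b$ is diagonalizable with integer eigenvalues and $[b,a]=\hbar^2a$. Since $\hbar^{-2}[a,a^{-1}b]=-1$, the algebra $H_\hbar[a^{-1}]$ is free over the centralizer of $a$, with basis the powers of $a^{-1}b$. This centralizer is $\bigoplus_{i\in\mathbb Z}Ca^i$, where $C$ is the centralizer of both $a$ and $b$. Therefore
$$H_\hbar[a^{-1}]=\mathbb F[\hbar]\langle a^{\pm1},b\rangle\otimes_{\mathbb F[\hbar]}C.$$
The algebra $C$ is positively graded with $C_0=\mathbb F$, and its slice at the origin is the slice of $H_\hbar$ at $e'$. So the completion of $C$ is the product of a formal Weyl algebra and the completion of $H'_\hbar$. Taking sums of homogeneous elements, we see that $C$ is the tensor product of a homogenized Weyl algebra and $H'_\hbar$. Now set $\hbar=1$ and $\hbar=0$.
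\end{proof}

\begin{corollary}\label{Cmoves}
In Theorem~\ref{T1}, (3) implies (1) and (2).
\end{corollary}
\begin{proof}
Let $\eta_j$ be the cocharacter with weights $\pm1$ on a hyperbolic plane in $M_j$ and weight 0 elsewhere. Take for $\nu$, in moves I--V respectively,
$$\eta_j+\eta_j',\qquad\eta_j,\qquad2\eta_j,\qquad(j+1)\eta_1,\qquad(j+\tfrac12)\eta_1+\tfrac12\eta_j,$$
where $\eta_j'$ belongs to a second plane in $M_j$. By (i) and (ii) of Section~\ref{SW}, exactly one basis vector $z_1$ has $\nu$-weight equal to its degree, and for all others the weight is smaller than the degree.

In I and II, $z_1=1\otimes A$ with $A^2=0$ and $A$ of rank 2 and 1. The type of $e+z_1$ is then given by the Clebsch--Gordan rule. In III, $z_1=f\otimes A$ with $A^2=0$ and $A$ of rank 1; the type is computed in Lemma~\ref{Lsharp} below. In IV and V, $z_1=w\wedge v$ with $w\in M_1$ isotropic and $v\in M_j$. In IV the vector $v$ is anisotropic, and $z_1$ extends its Jordan chain at both ends. In V it is isotropic, and $z_1$ extends two dual chains by one vector each. So in all cases the type is as in Table~1.

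For $\eta$ take $\eta_j$ in I, and $\eta_1$ in IV and V. In II and III all multiplicities are even, and we take the cocharacter of the adjoint group with weights $\pm\frac12$ on all of $V$.

Finally, two different orbits with the same partition are very even, and move II takes both to the same orbit.
\end{proof}

\section{Reduction modulo $p$}\label{Sp}
Put $L=\mathbb F(\mathfrak t)\supset\Ze(\g)$, and let $\varpi\in\mathfrak t(L)$ be the generic point. Let $\mathcal B^\circ$ be the open orbit, in the flag variety, of a maximal unipotent subgroup containing $\mathsf M$. Then $\mathcal B^\circ=\mathsf M\times Y$, where $Y$ is an affine space. For a regular weight with image $c\in\mathfrak c$, the twisted moment map embeds $T^*\mathcal B^\circ$ into the adjoint orbit as an open subset. Reduction by $\mathsf M$ gives a symplectic open embedding
\begin{equation}\label{Echart}T^*Y\subset X_{e,c}.\end{equation}
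Similarly, twisted differential operators give an embedding of $U=\Ue(\g)\otimes_{\Ze(\g)}L$ into $D=\mathcal D(\mathcal B^\circ)\otimes L$. Its reduction is a homomorphism
$$\iota:\Ue(\g,e)\otimes_{\Ze(\g)}L\to\mathcal D(Y)\otimes L.$$
The next lemma is a birational form of the localization theorem of~\cite{DK}.

\begin{lemma}\label{Lloc}
The map $\iota$ induces an isomorphism of quotient fields.
\end{lemma}
\begin{proof}
Let $d\in\mathcal D(Y)\otimes L$ and $J=\{u\in U:ud\in U\}$. Then $U/J$ embeds into $D/U$, whose Beilinson--Bernstein localization~\cite{BB} is supported outside $\mathcal B^\circ$. Hence $DJ=D$, and $J$ has nonzero image in $D/D\mathfrak m_e$.

By Skryabin's theorem~\cite[Appendix]{Pr0}, modules on which $\mathfrak m_e$ acts locally nilpotently are generated by their $\mathsf M$-invariants, and taking invariants is exact. So the image of $J$ in $U/U\mathfrak m_e$ contains an invariant $w$ with $\iota(w)\ne0$. The invariant $\iota(w)d$ lies in the image of $U/U\mathfrak m_e$, and hence in the image of $\iota$. Thus this image generates the Weyl skew field, and by~\cite{GK} it has Gelfand--Kirillov dimension at least $2\dim Y$. The source is a domain of dimension $2\dim Y$, as its associated graded algebra is $L[X_{e,0}]$. So $\iota$ is injective.
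\end{proof}

In large characteristic $p$, the map $\wp:\mathfrak t\to\mathfrak t$, $\xi\mapsto\xi^{[p]}-\xi$, induces a finite map $\wp:\mathfrak c\to\mathfrak c$. Let $c_p$ be the image of the generic point under it, viewed as a point over the function field of the source.

\begin{proposition}\label{Pp}
Assume (1) of Theorem~\ref{T1}. For almost all $p$ there are an algebraically closed field $k_p$ of characteristic $p$ and a birational symplectomorphism
$$X_{e,c_p}\times\mathbb A^{2m}\dashrightarrow X_{e',c_p}\times\mathbb A^{2m'}$$
over $k_p(\mathfrak c)$. The degrees of these maps and of their inverses are bounded independently of $p$.
\end{proposition}
\begin{proof}
Extend scalars to $L$. Lemma~\ref{Lloc} gives Weyl skew fields $\mathbb D,\mathbb D'$ over $L$ with semilinear actions of $\mathsf W$, and an equivariant $L$-linear isomorphism $\varphi:\mathbb D'\to\mathbb D$. Both have the same number $2n$ of canonical generators~\cite{GK}. We may replace $\mathbb F$ by a finitely generated field of definition. For almost all $p$ choose a discrete valuation of this field with uniformizer $p$, so that each nonzero element is a unit for almost all $p$. The Gauss norm extends it to $\mathbb D$ and $\mathbb D'$. The residue skew fields $\mathbb D_p,\mathbb D'_p$ are Weyl skew fields over the residue field $L_p$ of $L$.

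For almost all $p$, the map $\varphi$ induces a homomorphism from the Weyl algebra over $L_p$ to $\mathbb D_p$ whose image generates $\mathbb D_p$. It is injective, because a proper prime quotient has a center of smaller transcendence degree. So $\varphi$ preserves the valuations and induces $\varphi_p:\mathbb D'_p\cong\mathbb D_p$. The same applies to the elements of $\mathsf W$.

The center of $\mathbb D_p$ is $L_p(T^*Y\times\mathbb A^{2m})$, with the $p$-th powers of the canonical generators as coordinates. The bracket $[\cdot,\cdot]/p$ of lifts is the standard one up to sign~\cite{BK}, and $\varphi_p$ preserves it.

To bound degrees, let a canonical generator go to $b^{-1}a$, with $a,b$ of degree at most $d$. Write $(b^{-1}a)^p=P/Q$ in lowest terms in the central coordinates. The Weyl algebra is free of rank $p^{2n}$ over its center, and the norms $\mathrm Na,\mathrm Nb$ have degree at most $dp^{2n-1}$ in these coordinates. From $(P/Q)^{p^{2n}}=(\mathrm Na/\mathrm Nb)^p$ we get $\deg P,\deg Q\le d$.

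It remains to descend from $L_p$ to $L_p^{\mathsf W}$. For large $p$ the algebra $(\Ue(\g)/\Ue(\g)\mathfrak m_e)^{\mathsf M}$ in characteristic $p$ is generated by the reductions of the generators of $\Ue(\g,e)$, since their symbols generate the $\mathsf M$-invariant functions on $e+\mathfrak m^\perp$. So its image in $\mathbb D_p$ is fixed by $\mathsf W$. This algebra contains the invariants in the image of the $p$-center, that is, the functions on the Frobenius twist of $S_e$. The $p$-center maps to the center of $\mathcal D(\mathcal B^\circ)\otimes L_p$ by pullback along the moment map of weight $\wp(\varpi)$~\cite[1.3, 2.3]{BMR}. Hence these functions map to the center of $\mathbb D_p$ by pullback along~\eqref{Echart}, taken for this weight. So the center is $L_p(X_{e,c_p}\times\mathbb A^{2m})$, with $\mathsf W$ acting on $L_p$ only. The same holds for $e'$, and we take $\mathsf W$-invariants.
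\end{proof}

\section{Poisson maps and rational conjugacy}\label{Stor}
Let $F$ be a field containing $k=\overline{\mathbb Q}$, and let $c\in\mathfrak c(F)$ be regular. Let $x_c$ be the point over $c$ in the slice of the regular orbit, and let $T\subset G$ be its centralizer. An element $x\in\g(K)$ over $c$, where $K\supset F$, defines the class $\tau(x)\in H^1(K,T)$ of the torsor $\{g:gx_c=x\}$. Two such elements are $G(K)$-conjugate exactly when their classes agree. The key fact, valid in all types, is the following.

\begin{proposition}\label{Pval}
Let $K=\kappa((t))$, with $\kappa$ finitely generated over $F$, carry a continuous $F$-bilinear Poisson bracket. Let $x\in X_{e,c}(K)$ be such that evaluation $k[S_e]\to K$ is a Poisson map.

a) If the bracket preserves $\kappa[[t]]$, then $\tau(x)$ comes from $H^1(\kappa,T)$.

b) If $|\{u,v\}|<|uv|$ for all $u,v\in K^\times$, then $\tau(x)=0$.
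\end{proposition}

We will conjugate $x$ into smaller and smaller slices until it becomes integral, keeping track of the Galois action and of the bracket. Let $\overline K$ be an algebraic closure of $K$, realized by Puiseux series, and let $\Oo$ be its valuation ring.

\subsection{Chains of slices}
For two of our fixed nilpotent elements put
$$\Y=\Y_{e,e'}=\{(g,y)\in G\times S_{e'}:gy\in S_e\},\qquad a(g,y)=gy,\quad b(g,y)=y.$$
This is the preimage of the Poisson transversal $S_e\times S_{e'}$ under the two moment maps of $T^*G$. Hence $\Y$ is symplectic, $a$ is Poisson, $b$ is anti-Poisson, and pullbacks along $a$ commute with pullbacks along $b$; see~\cite{FM}. Both maps are smooth. By a dimension count, the Hamiltonian fields of the functions $b^*y_i$ form a basis of $\ker da$. The group $\Gm\times Q_e\times Q_{e'}$ acts by
$$(s,q,q')(g,y)=(qs^{-h}gs^{h'}q'^{-1},\,s\cdot q'y).$$

For $R\in|\overline K^\times|$, call a $\overline K$-point $z$ of an affine $\Gm$-variety \emph{$R$-bounded} if $s\cdot z$ is an $\Oo$-point when $|s|=1/R$. For $x\in S_e(\overline K)$ put $\|x\|=\max|x_i|^{1/d_i}$, the maximum over the linear coordinates. Let $P$ be the parabolic subgroup of nonnegative $h$-weights and $U^-$ the opposite unipotent radical.

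\begin{lemma}\label{Lbd}
Let $z=(g,y)\in\Y_{e,e'}(\overline K)$ be $R$-bounded, with $\|gy\|,\|y\|<R$. Then $e=e'$ and $\|gy\|=\|y\|$. If $\|y\|\le R'<R$, then $z$ is $R'$-bounded, and the corresponding reduction of $g$ lies in $U^-Q_e$.
\end{lemma}
\begin{proof}
We may assume $R=1$. The reduction of $g$ takes $e'$ to $e$. So $e=e'$, and the reduction lies in $Z_G(e)\subset P$. Write $g=up$ with $p\in P(\Oo)$, where $u\in U^-(\Oo)$ has trivial reduction. For $|s|>1$ the element $s^{-h}ps^h$ is integral and reduces into $Q_e$.

Suppose $s^{-h}us^h$ is integral with reduction $\bar u\ne1$, for some $s$ with $1<|s|<1/\|y\|$. Then $s\cdot y$ reduces to $e$, so $\bar ue\in S_e\cap Ge=\{e\}$. This contradicts $U^-\cap P=1$. Since $\Gm$ acts on $U^-$ with positive weights, $s^{-h}us^h$ is therefore integral whenever $1\le|s|\le1/\|y\|$. This gives the last assertion and $\|gy\|\le\|y\|$. The opposite inequality follows by symmetry.
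\end{proof}

A \emph{chain} for $x$ starts with $e_0=e$ and $x^0=x$. As long as $R_i=\|x^i\|>1$, it continues with an $R_i$-bounded point
$$(g_{i+1},x^{i+1})\in\Y_{e_i,e_{i+1}}(\overline K),\qquad g_{i+1}x^{i+1}=x^i,\quad\|x^{i+1}\|<R_i.$$
Such a point exists. Indeed, for $|s|=1/R_i$ the reduction $\xi$ of $s\cdot x^i$ is nilpotent, because $c$ is constant, and it differs from $e_i$. So $\xi$ lies in a larger orbit $Ge_{i+1}$, and we apply Hensel's lemma to $a$. Since the orbits grow, the chain ends at an integral point $x^r$. Put $g=g_1\cdots g_r$.

Take a second chain, and apply Lemma~\ref{Lbd} inductively to $(g_1'\cdots g_i')^{-1}(g_1\cdots g_i)$. We find that the chains have the same $e_i$ and $R_i$, and that $g'^{-1}g\in G(\Oo)$. A Galois conjugate of a chain is a chain. Hence
\begin{equation}\label{Ecoc}g^{-1}\sigma(g)\in G(\Oo)\qquad\mbox{for all }\sigma\in\mathrm{Gal}(\overline K/K).\end{equation}
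If $r\ge1$, the reduction of this element lies in $U^-Q_{e_r}$.

\subsection{Brackets along a chain}
Let $\sigma_0$ be a topological generator of the inertia group. Assume $r\ge1$. Let $u$ be a coordinate of $x$, of degree $d$, with $|u|=R_0^d$. We regard $x^i$ as the column of its coordinates, of degrees $d_j$, and write $\pi$ for the Poisson matrix of $S_{e_i}$ at $x^i$.

\begin{lemma}\label{Lchain}
There is a chain with the following properties.

a) There are elements $q_i\in Q_{e_i}(k)$ of finite order, with $q_0=1$, such that $\sigma_0(g_i)=q_{i-1}g_iq_i^{-1}$ and $\sigma_0(x^i)=q_ix^i$.

b) For $i\ge1$ the brackets in $\overline K$ have the form
$$\{x^i,x^i\}=\pi+\pi\beta\pi,\qquad\{x^i,u\}=u\pi\eta,$$
where the matrix $\beta$ and the column $\eta$ satisfy $|\beta_{jj'}|\le R_{i-1}^{2-d_j-d_{j'}}$ and $|\eta_j|\le R_{i-1}^{-d_j}$.
\end{lemma}
\begin{proof}
Suppose $x^i$ is constructed. The formulas of b) then hold with the bounds taken at $R_i$. For $i\ge1$ this is because the exponents are negative. For $i=0$ take $\beta=0$, and let $\eta$ be $u^{-1}$ times a coordinate vector.

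Choose a Puiseux monomial $s$ with $|s|=1/R_i$, such that the reduction $\xi$ of $s\cdot x^i$ has a coordinate equal to 1. We have $\sigma_0(s)=\zeta s$ with $\zeta$ a root of unity, and $(\zeta,q_i)$ fixes $\xi$. Write $h,h'$ for the neutral elements of $e_i,e_{i+1}$. Take $\bar g$ algebraic over $k(\xi)$ with $\bar ge_{i+1}=\xi$. Then $\bar g^{-1}q_i\zeta^{-h}\bar g$ has finite order and lies in $Z_G(e_{i+1})\zeta^{-h'}$. The group $Q_{e_{i+1}}\times\Gm$ is a Levi subgroup of $Z_G(e_{i+1})\rtimes\Gm$. So after changing $\bar g$ this element equals $q_{i+1}\zeta^{-h'}$, with $q_{i+1}\in Q_{e_{i+1}}(k)$ of finite order. In other words, $\Theta=(\zeta,q_i,q_{i+1})$ fixes the point $\bar z=(\bar g,e_{i+1})$ of $\Y$.

Let $\Sigma$ be the closure over $k$ of $\Gm\bar z$. It is $\Theta$-stable. The map $a|_\Sigma$ is generically finite, since $\bar z$ is algebraic over $k(\xi)$ and a coordinate of $\xi$ is 1. Hence it is an immersion at $\bar z$. So the ideal of $\Sigma$ contains eigenfunctions $\phi_j$ of $\Gm$ and $\Theta$ whose differentials form a basis of $(\ker da)^*$ at $\bar z$. Write $x,y$ for the coordinates of the two slices, pulled back to $\Y$, and put
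$$Z=\{\phi=0,\ \det\{\phi,y\}\ne0\}.$$
This affine variety is stable under $\Gm$ and $\Theta$, and \'etale over $S_{e_i}$. It has a unique $\Oo$-point $\hat z$ over $s\cdot x^i$ with reduction $\bar z$. Uniqueness gives $\sigma_0\hat z=\Theta\hat z$. Thus $(g_{i+1},x^{i+1})=s^{-1}\cdot\hat z$ continues the chain and satisfies a).

For b), replace $\phi$ by $\{\phi,y\}^{-1}\phi$. Then $\{\phi,y\}=1$ on $Z$, and $\phi_j$ has degree $2-d'_j$, where $d'_j=\deg y_j$. Let $J=\partial y/\partial x$ be the Jacobian matrix on $Z$, and let $\pi'$ be the Poisson matrix of $S_{e_{i+1}}$. The covectors $J\,dx-dy$ vanish on $TZ$, so they are combinations of the $d\phi_j$. Bracketing with $y$ determines the coefficients:
$$J\,dx=dy+\pi'\,d\phi.$$
Bracketing this identity with $x$ and with itself gives
$$J\pi=\pi'A,\qquad J\pi J^{\mathsf T}=\pi'+\pi'B\pi',\qquad\mbox{where }A=\{\phi,x\},\ B=-\{\phi,\phi\}.$$
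By the chain rule, b) holds for $x^{i+1}$ with $\beta'=B+A\beta A^{\mathsf T}$ and $\eta'=A\eta$. The entries $A_{jj'}$ and $B_{jj'}$ are regular functions on $Z$ of degrees $d_{j'}-d'_j$ and $2-d_j'-d'_{j'}$. Our point of $Z$ is $R_i$-bounded, so the bounds follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pval}]
Use the chain of Lemma~\ref{Lchain} if $r\ge1$. Since $x^r$ is integral, $x^r=g_*x_c$ with $g_*\in G(\Oo)$. By~\eqref{Ecoc}, the cocycle $(gg_*)^{-1}\sigma(gg_*)$ representing $\tau(x)$ takes values in $T(\Oo)$. This Galois module is the product of $T(\bar\kappa)$ and a uniquely divisible group, so only the reduction of the cocycle matters. Let $\bar x$ be the reduction of $x^r$. The brackets of the coordinates of $x^r$ reduce to the entries of $\pi(\bar x)$. Since $\bar x$ is regular, the kernel of $\pi(\bar x)$ is spanned by differentials of invariants.

We express the bracket of $K$ through $t\partial_t$ and the partial derivatives $\partial_i$ for a transcendence basis of $\kappa/F$. These derivations do not increase absolute values on $\overline K$.

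In case b), all coefficients of the bracket have absolute value less than 1. So $\pi(\bar x)=0$, which means that $e_r$ is regular. Then $x^r=x_c$ and $Q_{e_r}=1$, and we take $g_*=1$. The reduced cocycle lies in $T\cap U^-=1$.

In case a), it suffices to show $q_r=1$, for then the reduced cocycle is trivial on the inertia group. Suppose $q_r\ne1$. Then $r\ge1$, and $q_r$ acts nontrivially on $S_{e_r}$, since $G$ is adjoint. It fixes $\bar x$. Consider the linear coordinates which are eigenvectors of $q_r$ with eigenvalue different from 1. They vanish at $\bar x$, and $\pi(\bar x)$ is nondegenerate on their span. By Lemma~\ref{Lchain}b) we obtain $y_1,y_2\in\overline K$ with
\begin{equation}\label{Ebad}|y_i|<1,\qquad|\{y_1,y_2\}|=1,\qquad|\{y_i,u\}|<|u|.\end{equation}
The bracket is $\partial_t\wedge\partial+\sum a_{ij}\partial_i\wedge\partial_j$, where $\partial=\sum a_i\partial_i$ and all $a_i,a_{ij}$ lie in $\kappa[[t]]$. For $v\in\overline K$ put $w(v)=(t\partial_tv,\partial v)$. Then
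\begin{equation}\label{Ew}|t\{v,v'\}-\det(w(v),w(v'))|\le|tvv'|.\end{equation}
Since $|u|\ne1$, the first entry of $w(u)/u$ is a unit. Write $w(y_i)=\alpha_iw(u)/u+(0,\gamma_i)$; then $|\alpha_i|\le|y_i|<1$. By~\eqref{Ebad} and~\eqref{Ew} for the pair $y_i,u$, we have $|\gamma_i|<|t|$. Hence $|\det(w(y_1),w(y_2))|<|t|$, and~\eqref{Ew} gives $|\{y_1,y_2\}|<1$. This contradicts~\eqref{Ebad}.
\end{proof}

\subsection{Birational symplectomorphisms are conjugations}
From now on $\g$ is classical. Call a regular point $c\in\mathfrak c(F)$ \emph{generic} if the Galois group of $F$ acts on the characters of $T$ through the whole of $\mathsf W$.

\begin{theorem}\label{Tconj}
Let $c$ be generic. Suppose that a birational symplectomorphism over $F$ identifies the function fields of $X_{e,c}\times\mathbb A^{2m}$ and $X_{e',c}\times\mathbb A^{2m'}$ with a field $\mathcal F$. Then the generic points $x\in X_{e,c}(\mathcal F)$ and $x'\in X_{e',c}(\mathcal F)$ are $G(\mathcal F)$-conjugate.
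\end{theorem}
\begin{proof}
We may assume $m,m'\ge1$, since a purely transcendental extension is injective on $H^1(\cdot,T)$. By Proposition~\ref{Pval}a), $\tau(x)$ is unramified along every prime divisor of $X_{e',c}\times\mathbb A^{2m'}$. So it extends to a torsor on an open subset $X$ whose complement has codimension at least 2. Write $\overline X$ for $X$ over an algebraic closure of $F$. By~\eqref{Echart}, $\overline X$ has only constant units, so there is an exact sequence~\cite[2.0]{CS}
$$0\to H^1(F,T)\to H^1(X,T)\to\Hom_{\mathrm{Gal}}(X^*(T),\Pic\overline X).$$
Here $X^*(T)$ is the root lattice. The image of $\tau(x')$ is the restriction of the natural map $j:\Lambda\to\Pic\overline X$ from the weight lattice.

We claim that $j$ generates the last group of the sequence. This is clear for regular $e'$, so let $e'$ be non-regular. Because of the open affine space~\eqref{Echart}, $\Pic\overline X$ is the second integral cohomology of a regular complex fiber. By Grothendieck's simultaneous resolution this is $H^2(\mathcal B_{e'},\mathbb Z)$, where $\mathcal B_{e'}$ is the Springer fiber, and $j$ is restriction from the flag variety~\cite[\S5]{LNS}. The Springer fiber contains a line of each simple type, so $j$ is injective with torsion-free cokernel. By~\cite[Lemma~5.2]{LNS}, the rank of $H^2(\mathcal B_{e'},\mathbb Z)$ is at most the rank for the subregular orbit. The latter is $2l-1$, $l+1$, $l$ in types $B$, $C$, $D$. So the cokernel has rank less than $l$. Since $\Lambda\otimes\mathbb Q$ is absolutely irreducible, every equivariant homomorphism lands in $j(\Lambda)$ and is a rational multiple of $j$. The multiple is an integer, because the root $\varepsilon_1-\varepsilon_2$ is primitive in $\Lambda$. This proves the claim.

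Thus $\tau(x)=n\tau(x')+\tau_0$ with $n\in\mathbb Z$ and $\tau_0\in H^1(F,T)$. Filter the functions on $X_{e',c}\times\mathbb A^{2m'}$ by degree, giving degree 1 to the coordinates of the second factor. This defines a valuation of $\mathcal F$ for which the bracket lowers degrees by 2. By Proposition~\ref{Pval}b), $\tau(x)$ and $\tau(x')$ vanish over the completion, and hence so does $\tau_0$. The residue field is $F(X_{e',0}\times\mathbb A^{2m'-1})$, and this variety has a smooth $F$-point. So the completion embeds into a field of iterated Laurent series over $F$. Such an extension is injective on $H^1(\cdot,T)$, and therefore $\tau_0=0$.

The class $\tau(x')$ is induced from a maximal torus of $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$. This is the norm-one torus of a quadratic extension of \'etale algebras, so $2\tau(x')=0$. Hence $\tau(x)\in\{0,\tau(x')\}$. By symmetry $\tau(x')\in\{0,\tau(x)\}$, and so $\tau(x)=\tau(x')$.
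\end{proof}

\begin{corollary}\label{Cabs}
Assume (1) or (2) of Theorem~\ref{T1}. Then the following holds over an algebraically closed field $k$, which is either $\mathbb F$ or can be chosen of arbitrarily large characteristic. There is a dense open $S^\circ\subset S_e$ such that, for $E=E_0((t))$ with $E_0\supset k$, every $x\in S^\circ(E)$ with all eigenvalues of absolute value less than 1 is $G(E)$-conjugate into $S_{e'}(E)$. The same holds with $e$ and $e'$ exchanged.
\end{corollary}
\begin{proof}
In case (2), apply Theorem~\ref{Tconj} to the generic point of $\mathfrak c$ and specialize the coordinates of $\mathbb A^{2m}$. We get a rational map $g:S_e\dashrightarrow G$ with $g(x)x\in S_{e'}$.

In case (1), let $F$ be a nonprincipal ultraproduct of the fields $k_p(\mathfrak c)$ of Proposition~\ref{Pp}. It has characteristic 0, and the $c_p$ define a generic point $c\in\mathfrak c(F)$. As their degrees are bounded, the maps of that proposition define a birational symplectomorphism over $F$. By Theorem~\ref{Tconj} and \L o\'s's theorem, for infinitely many $p$ there is a rational map $g:S_e\times_{\mathfrak c,\wp}\mathfrak c\dashrightarrow G$ over $k_p$ which conjugates the first coordinate into $S_{e'}$. The source is finite over $S_e$. Let $S^\circ$ be the complement of the image of the indeterminacy locus. A point $x$ as in the statement lifts to an $E$-point of the source. Indeed, on the open unit ball of $\mathfrak t$ the map $\wp$ has the inverse $\xi\mapsto-\sum_{i\ge0}\xi^{[p]^i}$, which commutes with $\mathsf W$ and with the Galois group.
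\end{proof}

\section{Slodowy slices and quadratic forms}\label{Squad}
Let $k$ be algebraically closed, of characteristic 0 or of large characteristic. Let $E=k((b_1))((b_2))\cdots((t))$, with finitely but sufficiently many variables, and with the $t$-adic absolute value. By Springer's theorem, the Witt group of $E$ is the $\mathbb F_2$-vector space with basis $\langle b\rangle$, $b\in E^\times/E^{\times2}$. The dimension of the anisotropic form in a class is its number of terms; we denote it by $\dim$.

\subsection{Witt classes attached to an element}
A \emph{radius} is a positive real number $\rho$ which is not a rational power of $|t|$. Let $E_\rho$ be the completion of $E(u)$ for the norm $|\sum a_iu^i|=\max|a_i|\rho^i$, with the involution $u\mapsto-u$. Each nonzero element has a unique dominant monomial. So a nondegenerate hermitian form $\psi$ over $E_\rho$ can be diagonalized with entries in $E^\times$. As in Springer's theorem, the resulting Witt class $[\psi]_\rho$ over $E$ is well defined. It does not change under small perturbations of $\psi$. For a form over $E(u)$ we write $[\psi]_\infty$ for the value at all large radii.

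Let $x\in\g(E)$ and let $\Xi\subset V\otimes E$ be a subspace. Consider the forms
$$\psi=((u-x)\,\cdot,\cdot)\mbox{ on }V\otimes E,\qquad\phi=((u-x)^{-1}\cdot,\cdot)\mbox{ on }\Xi.$$
They are hermitian for $\mathfrak{sp}$. For $\mathfrak{so}$ we divide them by $u$ before taking Witt classes. Let $R\in E[u]$ be the determinant of $\psi$ on $\Xi^\perp$. By Jacobi's identity, $R$ is a nonzero constant multiple of $\det(u-x)\det\phi$. Put
$$\gamma_x(\rho)=[\psi]_\rho,\qquad\delta(\rho)=[\psi|_{\Xi^\perp}]_\rho\quad\mbox{if }R\ne0.$$
The class $\gamma_x(\rho)$ is locally constant in $x$. Elements of $G(E)$ come from similitudes of $V$, so conjugation multiplies all $\gamma_x(\rho)$ by one scalar.

\begin{lemma}\label{Lpen}
Suppose $R\ne0$, and count its roots with multiplicities.

a) We have $\gamma_x(\rho)=\delta(\rho)+[\phi]_\rho$.

b) At least $\dim(\delta(\rho)-\delta(\rho'))$ roots have absolute value between $\rho$ and $\rho'$.

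c) If $\g$ is orthogonal, at least $\dim\delta(\rho)$ roots have absolute value less than $\rho$.
\end{lemma}
\begin{proof}
The $\psi$-orthogonal complement of $\Xi^\perp$ is $(u-x)^{-1}\Xi$, on which $\psi$ becomes $-\phi$. This gives a).

On $\Xi^\perp$ write $\psi=u\psi_0-\psi_1$. One of $\psi_0,\psi_1$ is symmetric and the other is skew. The Weierstrass decomposition of this pencil gives $\Xi^\perp=V_{<\rho}\oplus V_{>\rho}$, orthogonal for both forms. Here $V_{<\rho}$ belongs to the roots of absolute value less than $\rho$, and $V_{>\rho}$ to the other roots and to $\infty$. On $V_{<\rho}$ the binomial series for $\sqrt{1-u^{-1}\psi_0^{-1}\psi_1}$ converges and identifies $\psi$ with $u\psi_0$. In the same way $\psi\cong-\psi_1$ on $V_{>\rho}$. The skew form contributes a hyperbolic summand. So $\delta(\rho)$ is the class of $\psi_1|_{V_{>\rho}}$ for $\mathfrak{sp}$, and of $\psi_0|_{V_{<\rho}}$ for $\mathfrak{so}$. This gives b) and c).
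\end{proof}

\subsection{The Witt classes which occur in a slice}
Let the partition $\lambda$ of $e$ be reduced. Put $n_j=\lfloor m_j/2\rfloor$, with $n_j=0$ for $j\le0$. Group the parts equal to $j$ into $n_j$ pairs and at most one single part. Replace each pair $(j,j)$ by $(j+d,j-d)$, where $d=1$ for bad $j$ and $d=2$ for good $j$. The resulting partition $\lambda^\sharp$ has only good parts. (For $d=1$ this is the raising operation of~\cite{JLS}.) For bad $\theta\ge0$ put
$$c_\theta=\#\{i:\lambda_i^\sharp>\theta\},\qquad s_\theta=n_{\theta-1}+n_\theta+n_{\theta+1},\qquad\epsilon_\theta=\#\{i:\lambda_i>\theta\}\bmod2\in\{0,1\}.$$
Thus $s_\theta$ counts the pairs with $j-d<\theta<j+d$.

Decompose each $M_j$ into $n_j$ hyperbolic planes $\langle v,v^*\rangle$ and at most one line, and decompose $V$ accordingly. For each plane take a new variable $a$ among the $b_i$. Add to $e$ the element $a\,f^{d-1}\otimes A$, where $Av=v^*$ and $Av^*=0$. This gives $e^\sharp\in S_e(E)$. The \emph{label} of a nondegenerate Jordan block of a nilpotent $x$, of size $i$ and with cyclic vector $v$, is the square class of $(x^{i-1}v,v)$.

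\begin{lemma}\label{Lsharp}
The element $e^\sharp$ is an orthogonal sum of Jordan blocks of sizes $\lambda^\sharp$. A single part gives a block with label 1, and the blocks of a pair have label $a$.
\end{lemma}
\begin{proof}
A single part gives a block defined over $k$. On the summand of a pair put $x=e^\sharp$. By weights, $x^{j+d}v=0$, and $(x^iv,v)=0$ unless $i=j+d-1$. For this $i$ it equals $aB_j(v^*,v)$ times $j$ if $d=1$, and times $\sum_{0<n<j}n(j-n)$ if $d=2$. So $v$ generates a nondegenerate block of size $j+d$ with label $a$. Since $x$ is nilpotent and $\dim\ker x\le2$, the complement is one block of size $j-d$, if $j>d$.

Consider the symmetric one of the forms $(\cdot,\cdot)$ and $(x\,\cdot,\cdot)$, modulo its radical. Its Witt class is the sum of the labels. It vanishes on the Jordan chain of $v^*$, so it is hyperbolic if $j>d$. Hence the two labels agree.
\end{proof}

The next two lemmas give an upper bound for the Witt classes in $S_e$, and an element which attains it.

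\begin{lemma}\label{Lup}
For each bad $\theta\ge0$ there is a subspace $\Xi_\theta\subset V$ of dimension $c_\theta$ such that, for all $x$ in a Zariski dense open subset of $S_e(E)$,
$$R\ne0,\qquad\deg R\le\sum_{i>c_\theta}\lambda_i^\sharp,\qquad\dim([\phi]_\infty-\epsilon_\theta\langle1\rangle)\le s_\theta.$$
\end{lemma}
\begin{proof}
Let $L_j\subset M_j$ be the isotropic subspace spanned by the vectors $v$. Put
$$\Xi_\theta=L_{\theta-1}\oplus L_\theta\oplus L_{\theta+1}^\perp\oplus\bigoplus_{j>\theta+1}M_j,$$
with the orthogonal taken in $M_{\theta+1}$. It has dimension $c_\theta$. For $v\in M_i$ and $w\in M_j$, expand $(u-x)^{-1}$ and compare $h$-weights. This gives
$$u^{(i+j)/2}\phi(v,w)=B(v,w)+u^{-1}B'(v,w)+O(u^{-3/2}).$$
Here $B=\bigoplus B_j$ and $B'=\bigoplus jB_j(x_0\cdot,\cdot)$, where $x_0$ is the component of $x$ of degree 2. If $i\equiv j\pmod2$, only integer powers of $u$ occur.

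For $x=e^\sharp$ the form $\phi$ is an orthogonal sum over the summands of $V$. Each summand contributes zero, a line $\langle v\rangle$, or its whole multiplicity space. The form is nondegenerate on the line by the proof of Lemma~\ref{Lsharp}, and on the whole space by the expansion. So $R\ne0$ for general $x$.

The radical of $B$ on $\Xi_\theta$ is $L_{\theta-1}\oplus L_\theta\oplus L_{\theta+1}$, of dimension $s_\theta$. On a graded complement the class of $\phi$ at $\infty$ is given by its leading term, and equals $\epsilon_\theta\langle1\rangle$. This proves the last inequality.

By (R1), the spaces $L_{\theta\pm1}$ have dimension at most 1. The form $B'$ vanishes on their sum, because it is block diagonal and skew for good $j$. So the normalized matrix stays bounded at $u=\infty$ if we rescale $L_{\theta\pm1}$ by $u$ and $L_\theta$ by $u^{1/2}$. Hence $\det\phi$ vanishes at $\infty$ to order at least
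$$\sum_{j>\theta}jm_j-(\theta-1)n_{\theta+1}+(\theta+1)(n_\theta+n_{\theta-1})=\sum_{i\le c_\theta}\lambda^\sharp_i.$$
This bounds $\deg R$.
\end{proof}

\begin{lemma}\label{Ltest}
There are $y\in G(E)S_e(E)$, with eigenvalues of absolute value less than 1, and increasing radii $\rho_\theta$, indexed by the bad $\theta$ with $0<\theta\le N+2$, such that the following holds for $\Gamma_\theta=\gamma_y(\rho_\theta)-\gamma_y(\infty)$.

a) $\Gamma_\theta$ has exactly $\epsilon_\theta+s_\theta+c_\theta$ terms. They are $\langle1\rangle$ if $\epsilon_\theta=1$, the labels of the pairs with $j-d<\theta<j+d$, and $c_\theta$ terms which occur in no other $\Gamma_{\theta'}$.

b) $\dim(\Gamma_\theta-\Gamma_{\theta+2})=2c_\theta$ for $\theta\le N$. If $\g$ is orthogonal, $\dim\gamma_y(\rho_2)=c_0$.
\end{lemma}
\begin{proof}
Let $D$ be a large integer. Replace each block of $e^\sharp$, of size $i$ and label $a$, by the element of its own Slodowy slice with characteristic polynomial
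$$P=u^{\,i\bmod2}\prod_{0<\theta<i,\ \theta\text{ bad}}(u^2-t^{2(D-\theta)}b_\theta).$$
Here the $b_\theta$ are new variables, different for different blocks. Let $y$ be the direct sum. It tends to $e^\sharp$ as $D\to\infty$, and $G(E)S_e(E)$ is open by the implicit function theorem. So $y$ lies in this set.

Choose $|t|^{D-\theta+1}<\rho_\theta<|t|^{D-\theta}$. In one block take for $\Xi$ the lowest weight line. Then $\phi=a/P$ and $R$ is constant. By Lemma~\ref{Lpen}, the block contributes $\langle a\rangle+\langle a\prod_{\theta'\ge\theta}b_{\theta'}\rangle$ to $\Gamma_\theta$ if $i>\theta$, and 0 otherwise. Summing gives a).

Blocks of $e^\sharp$ of the same size have different labels. So in $\Gamma_\theta-\Gamma_{\theta+2}$ each of the $c_\theta$ blocks of size greater than $\theta$ contributes two terms, and nothing cancels. For $\mathfrak{so}$, a block contributes $\langle a\rangle$ to $\gamma_y(\infty)$, and hence one term to $\gamma_y(\rho_2)$. These terms are also distinct.
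\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{SprT}
Every partition is connected to a reduced one. So, by Corollary~\ref{Cmoves}, the theorem follows from the next proposition.

\begin{proposition}
Assume (1) or (2), and let the partitions $\lambda,\lambda'$ of $e,e'$ be reduced. Then $\lambda=\lambda'$.
\end{proposition}
\begin{proof}
We work over the field $k$ of Corollary~\ref{Cabs}. Primes mark the data of $\lambda'$. Take $y$ and $\rho_\theta$ from Lemma~\ref{Ltest} for $\lambda$. Let $\Omega$ be the set of $x\in\g(E)$ which have eigenvalues of absolute value less than 1 and satisfy, for some $\mu\in E^\times$,
$$\gamma_x(\rho)=\mu\gamma_y(\rho)\qquad\mbox{for all }\rho=\rho_\theta\mbox{ and for }\rho=\infty.$$
This set is $t$-adically open and $G(E)$-stable, and it meets $S_e(E)$. Nonempty open subsets of an affine space over $E$ are Zariski dense. So $\Omega$ meets $S_{e'}(E)$ by Corollary~\ref{Cabs}. It then contains a point $x\in S_{e'}(E)$ to which Lemma~\ref{Lup} applies for all $\theta$.

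\emph{Step 1: $\lambda^\sharp=\lambda'^\sharp$.} Fix a bad $\theta\ge0$, and put $\Xi=\Xi_\theta'$ and $n=c'_\theta$. Write $z_+=\max(z,0)$. We have $\dim[\phi]_\rho\le n$ for every $\rho$. By Lemmas~\ref{Lpen} and~\ref{Ltest}b), for each bad $\eta$ with $0<\eta\le N$ the polynomial $R$ has at least $2(c_\eta-n)_+$ roots between $\rho_\eta$ and $\rho_{\eta+2}$. For $\mathfrak{so}$ it also has at least $(c_0-n)_+$ roots below $\rho_2$. The columns of $\lambda^\sharp$ have lengths $c_1,c_1,c_3,c_3,\dots$ for $\mathfrak{sp}$, and $c_0,c_2,c_2,c_4,c_4,\dots$ for $\mathfrak{so}$. Therefore
\begin{equation}\label{Ecount}\sum_{i>n}\lambda_i^\sharp\le\deg R\le\sum_{i>n}\lambda_i'^\sharp.\end{equation}
As functions of $n$, the left side is convex and the right side is linear between the values $c'_\theta$. So the outer inequality holds for all $n\ge0$. Exchanging $e$ and $e'$ gives $\lambda^\sharp=\lambda'^\sharp$.

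\emph{Step 2: two identities.} Now~\eqref{Ecount} is an equality, so we have counted all roots of $R$. Let $\theta>0$. Since $c_\eta\le n$ for $\eta\ge\theta$, no root lies above $\rho_\theta$. Hence $\delta(\rho_\theta)=\delta(\infty)$ and $\mu\Gamma_\theta=[\phi]_{\rho_\theta}-[\phi]_\infty$. Lemma~\ref{Lup} gives
\begin{equation}\label{Ekey}\dim(\Gamma_\theta+\epsilon'_\theta\langle\mu\rangle)\le c_\theta+s'_\theta.\end{equation}
By Lemma~\ref{Ltest}a), this implies $s_\theta+\epsilon_\theta\le s'_\theta+\epsilon'_\theta$. By symmetry,
\begin{equation}\label{Eone}s_\theta+\epsilon_\theta=s'_\theta+\epsilon'_\theta\qquad(\theta>0\mbox{ bad}).\end{equation}
The multiplicity of a good $j\ge2$ in $\lambda^\sharp$ is
$$(m_j\bmod2)+s_{j-1}+s_{j+1}-2n_j,\qquad\mbox{where }m_j\bmod2=\epsilon_{j-1}+\epsilon_{j+1}-2\epsilon_{j-1}\epsilon_{j+1}.$$
So Step~1 and~\eqref{Eone} give
\begin{equation}\label{Etwo}n_j+\epsilon_{j-1}\epsilon_{j+1}=n'_j+\epsilon'_{j-1}\epsilon'_{j+1}\qquad(j\ge2\mbox{ good}).\end{equation}

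\emph{Step 3: the sets $\mathcal E=\{\theta>0:\epsilon_\theta=1\}$ and $\mathcal E'$ coincide.} By symmetry it suffices to prove $\mathcal E'\subset\mathcal E$. For $\theta\in\mathcal E'$, formulas~\eqref{Ekey} and~\eqref{Eone} show that adding $\langle\mu\rangle$ shortens $\Gamma_\theta$. So $\langle\mu\rangle$ is a term of $\Gamma_\theta$ for every $\theta\in\mathcal E'$. If $\mu$ is a square, we are done by Lemma~\ref{Ltest}a). This is always so in type $B$, where $\gamma_x(\infty)=\gamma_y(\infty)=\langle1\rangle$.

In types $C$ and $D$, suppose that $\mu$ is not a square and $\mathcal E'\ne\emptyset$. The set $\mathcal E'$ has at least two elements, since otherwise $\lambda'$ would be the result of move II. A term other than $\langle1\rangle$ which occurs in two classes $\Gamma_\theta$ is the label of a pair $(j,j)$ with $j$ good, and it occurs only for $\theta=j\pm1$. So $\mathcal E'=\{j-1,j+1\}$. Then $n_j'=1$, since otherwise $\lambda'$ would be the result of move III. The right side of~\eqref{Etwo} equals 2, while $n_j\le1$. Hence $j\pm1\in\mathcal E$, as required.

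Now~\eqref{Etwo} gives $n_j=n'_j$ for good $j\ge2$, and for $\mathfrak{so}$ we have $n_1=n_1'=0$. Then~\eqref{Eone} gives $n_\theta=n'_\theta$ for bad $\theta$. The parities of the $m_j$ are determined by $\mathcal E$ and $N$. Thus $\lambda=\lambda'$.
\end{proof}

\end{document}
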